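\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[A recurrence criterion for two-dimensional Gaussian flows]
{A recurrence criterion for two-dimensional Gaussian flows and cycle
  random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We determine when a Brownian particle carried by a stationary,
  divergence free, Gaussian velocity field in the plane is recurrent.
  Let $K(r)$ be the variance of the stream function at scale $r$. If
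  $K$ grows regularly, the particle is almost surely recurrent when
  $\int^\infty dr/(r\sqrt{K(r)})$ diverges, and almost surely
  transient when it converges. The field need be neither isotropic nor
  small. The same criterion holds for cycle random walks with Gaussian
  winding numbers. When $K$ grows like a power, transience survives
  arbitrary lower order perturbations of the winding numbers.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of P\'olya, the plane has been known as the borderline
case for recurrence. A divergence free drift preserves the Lebesgue
measure and can only increase capacities. It is thus natural to ask how
strong a stationary drift of this kind must be to make a planar
diffusion, or random walk, transient.

Gaudilli\`ere and Landim \cite{gl} proved a Dirichlet principle for non
reversible Markov chains. They deduced that a two-dimensional cycle
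random walk is recurrent if its winding numbers, which form the lattice
stream function, have bounded second moments. Their argument needs no
independence. In the opposite direction, transience is known for some
particular walks whose winding numbers grow like a power of the
distance. These are the stratified models of \cite{cp, gn}, for which
Br\'emont \cite{br} found an exact criterion, and the randomly oriented
Manhattan lattice, settled recently by Bou-Rabee and Peres \cite{bp}.

For Gaussian velocity fields most of the work concerns the mean square
displacement. Superdiffusive bounds were obtained in \cite{ko, tv}. The
case in which the stream function is the free field is now well
understood \cite{cht, cmow, abk1}, and self-similar stream functions
with a sufficiently small Hurst exponent are treated in \cite{abk2}. To
our knowledge, the threshold between recurrence and transience has not
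been located outside the stratified case.

We locate it in this article. Let $K(r)$ be the variance of the stream
function at scale $r$. For Gaussian fields with a regularly growing $K$,
we prove that recurrence holds if and only if
\begin{equation}
\label{01}
\int_1^\infty \frac{dr}{r\,\sqrt{K(r)}} \;=\; \infty\;.
\end{equation}
The transition thus takes place at $K(r)=(\log r)^2$. In comparison,
the hypothesis of \cite{gl} means that $K$ is bounded, and radial test
functions such as theirs lead to the integral without the square root.
The angular distribution of the spectrum plays no role in \eqref{01}:
isotropic fields, shear flows and Manhattan flows obey the same
criterion. In particular, the process is transient for every Hurst
exponent in $(0,1)$. This last conclusion is stable enough to reach
fields which are not Gaussian, and it contains the transience theorems
of \cite{cp, bp}.

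The square root has a classical heuristic explanation \cite{bg}. A weak
mode with wave vector $k$ and variance $dK$ adds to a diffusion matrix
$\sigma$ the matrix $k^\perp\otimes k^\perp\, dK/(k\cdot\sigma k)$. The
determinant increases by $dK$, whatever $k$ is, so that a dyadic annulus
of radius $r$ should have a resistance of order $K(r)^{-1/2}$.

We turn this computation into a construction of test functions for the
Dirichlet and the Thomson principles. Variational principles were
applied to random flows in \cite{fp, fa, ko}. Correctors built one scale
at a time appear in \cite{cmow}, and their composition from the large
scales to the small ones in \cite{av}. In the present construction the
frequency shells are ellipses which follow the effective anisotropy, and
each error is measured in the energy of its own scale. Moreover, the
correctors are damped when the field is strong, which makes the argument
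work outside the perturbative regime.

\section{Notation and main results}
\label{sec1}

Let $\nu$ be a measure on $\bb R^2\setminus\{0\}$, invariant under
$k\mapsto -k$, such that $\int (|k|^2+|k|^6)\,\nu(dk)<\infty$. Denote by
$\psi$ the centered Gaussian field on $\bb R^2$ with $\psi(0)=0$ and
\begin{equation*}
\mb E\big[(\psi(x)-\psi(y))^2\big] \;=\;
\int \big|e^{ik\cdot(x-y)}-1\big|^2\,\nu(dk)\;.
\end{equation*}
The symbols $\mb P$, $\mb E$ always refer to the environment. Let $J$ be
the rotation by $\pi/2$. The field $b=J\nabla\psi$ is stationary,
divergence free and of class $C^1$. By \emph{the diffusion} we mean the
process with generator
\begin{equation*}
L \;=\; \Delta + A\;, \qquad Af \;=\; b\cdot\nabla f\;.
\end{equation*}
Its Dirichlet form is $D(f)=\int|\nabla f|^2dx$.

We define cycle random walks as in \cite[Section 5]{gl}. Identify the
faces of $\bb Z^2$ with their centers, and let $W$ be a real function on
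the faces, called the \emph{winding number}. For neighbors $x$, $y$, let
$a^+$, $a^-$ be the faces to the left and to the right of the arc
$(x,y)$, and set $c_a(x,y)=W(a^+)-W(a^-)$. This flow is divergence free.
Given symmetric conductances $c_s\ge|c_a|$, the walk jumps from $x$ to
$y$ at rate $c_s(x,y)+c_a(x,y)$. The counting measure is stationary. The
Dirichlet form and the anti-symmetric part of the generator $L$ are
\begin{equation*}
D(f)=\frac12\sum_{x,y}c_s(x,y)[f(y)-f(x)]^2\;,\quad
(Af)(x)=\sum_y c_a(x,y)[f(x)+f(y)]\;.
\end{equation*}
The \emph{Gaussian cycle walk} corresponds to $W=\psi$ and
$c_s=1+|c_a|$.

The strength of the field is measured by
\begin{equation*}
K(r) \;=\; 1+\nu\big(\{k: |k|>1/r\}\big)\;,\quad r\ge1\;.
\end{equation*}
We write $u\asymp v$ if $u/v$ stays between two positive constants.

\begin{theorem}
\label{t1}
Suppose that $K(2r)-K(r)\asymp r^{2H}\ell(\log r)$ for large $r$, where
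$H\in(-\infty,1)$ and $\ell$ is a regularly varying function. Then the
diffusion and the Gaussian cycle walk are almost surely recurrent if
\eqref{01} holds, and almost surely transient otherwise.
\end{theorem}

For instance, let $\nu$ have a density of order
$|k|^{-2-2H}(\log 1/|k|)^{a}$ near the origin. The two processes are
recurrent exactly when $H<0$, or when $H=0$ and $a\le1$. The free field
is the case $H=a=0$.

\subsection{Estimates on the Green function}

Theorem \ref{t1} follows from two more precise statements. Fix a smooth,
even probability density $\zeta$ supported in $\{|x|\le1/10\}$. For the
diffusion, let
\begin{equation*}
G_\lambda \;=\; \<\zeta,(\lambda-L)^{-1}\zeta\>\;,\quad \lambda>0\;,
\qquad G_0=\lim_{\lambda\downarrow0}G_\lambda\;,
\end{equation*}
where $(\lambda-L)^{-1}$ is the resolvent of the minimal process. For a
walk,replace $\zeta$ by the indicator of the origin. The process is transient
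if and only if $G_0<\infty$ (see \cite[Chapter 4]{pi} for diffusions).
The next two theorems apply both to the diffusion and to the Gaussian
cycle walk.

\begin{theorem}
\label{t2}
Suppose that
\begin{equation}
\label{02}
K(2r)/K(r) \;\le\; 1+C_0(\log r)^{-4/5}\;,\quad r\ge2\;.
\end{equation}
Let $I(\lambda)=\int_1^{1/\sqrt\lambda}dr/(r\sqrt{K(r)})$. There is a
finite constant $C$ such that, for all $0<\lambda\le1/4$ and $t>0$,
\begin{equation*}
C^{-1}I(\lambda)\le\mb E[G_\lambda]\le C\,I(\lambda)\;,\qquad
\mb P\big[G_\lambda\le t\,I(\lambda)\big]\le
C\,\big\{t+I(\lambda)^{-1}\big\}\;.
\end{equation*}
\end{theorem}

\begin{theorem}
\label{t3}
Suppose that, for some $0<\gamma<1$,
\begin{equation}
\label{03}
K(tr)\;\le\;C_0\,t^{2\gamma}K(r)\;,\quad t,r\ge1\;,
\end{equation}
and that $\log K(r)/(\log\log r)^2\to\infty$ as $r\to\infty$. Then
$\mb E[G_0]<\infty$.
\end{theorem}

\noindent{\sl Proof of Theorem \ref{t1}.} If $H\le0$, then
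$K(2r)-K(r)\le CK(r)/\log r$, and Theorem \ref{t2} applies. When $I$ is
bounded, it gives $\mb E[G_0]<\infty$. When $I$ is unbounded, it gives
$\mb P[G_0\le M]\le C(M+1)/I(\lambda)\to0$ for each $M$. If $H>0$, then
$K(r)\asymp r^{2H}\ell(\log r)$. The integral in \eqref{01} converges,
and Theorem \ref{t3} applies with any $\gamma\in(H,1)$. \qed
\smallskip

The last two theorems also cover intermediate rates, such as
$K(r)=\exp\{(\log r)^a\}$, $0<a<1$. We do not treat the endpoint $H=1$,
and we do not claim that the criterion holds for arbitrarily irregular
spectra.

\subsection{Winding numbers which are not Gaussian}

In the next result, proved in Section \ref{sec4}, $W$ and $c_s$ need not
be stationary and may depend on $\psi$ in any way.

\begin{theorem}
\label{t4}
Suppose that \eqref{03} holds and that $K(r)\ge c\,r^{2\alpha}$ for some
$c,\alpha>0$. Consider a cycle random walk whose environment is defined
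on the same probability space as $\psi$. Assume that $c_s$ lies between
two positive constants and that, for some $\alpha'<\alpha$, almost
surely,
\begin{equation*}
W(a)-\psi(a)\;=\;O\big(|a|^{\alpha'}\big)\;,\quad |a|\to\infty\;.
\end{equation*}
Then the walk is almost surely transient.
\end{theorem}

\subsection{The variational principles}

Let $\|f\|_{1,\lambda}^2=\lambda\<f,f\>+D(f)$, and denote by
$\|\cdot\|_{-1,\lambda}$ the dual norm. Call $f$ \emph{admissible} if
$f$, $\nabla f$ and $fb$ are square integrable or, on the lattice, if
$\sum_{x\sim y}[1+c_s(x,y)]f(x)^2<\infty$. We use the following
resolvent form of the Dirichlet principle of \cite{gl} and of its dual,
the Thomson principle. It is well known, cf.\ \cite{klo, lms}. We recall
the proof because our coefficients are unbounded.

\begin{lemma}
\label{l1}
For every admissible $f$ and every $\lambda>0$,
\begin{align}
\label{04}
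\<\zeta,f\>^2&\;\le\;2\,G_\lambda\,
\big\{\|f\|_{1,\lambda}^2+\|Af\|_{-1,\lambda}^2\big\}\;,\\
\label{05}
G_\lambda&\;\le\;2\,
\big\{\|f\|_{1,\lambda}^2+\|\zeta-Af\|_{-1,\lambda}^2\big\}\;.
\end{align}
\end{lemma}

\begin{proof}
Let $u=(\lambda-L)^{-1}\zeta$ and $u^*=(\lambda-L^*)^{-1}\zeta$. These
are increasing limits of solutions of Dirichlet problems in bounded
domains. Since $A$ is anti-symmetric, it follows that
$\<\zeta,u\>=\<\zeta,u^*\>=G_\lambda$, and that $\|u\|_{1,\lambda}^2$
and $\|u^*\|_{1,\lambda}^2$ are at most $G_\lambda$. For compactly
supported $f$,
\begin{equation*}
\<\zeta,f\>\;=\;\<u,f\>_{1,\lambda}+\<u,Af\>
\;=\;\<u^*,f\>_{1,\lambda}-\<u^*,Af\>\;.
\end{equation*}
As $Af$ is the divergence of $fb$, or of $c_a(x,y)[f(x)+f(y)]$, a
cutoff extends these identities to admissible functions. The first one
gives \eqref{04}. Together they give
$2G_\lambda=\<u+u^*,\zeta-Af\>+\<u^*-u,f\>_{1,\lambda}$, which yields
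\eqref{05}.
\end{proof}

\section{Adapted scales}
\label{sec2}

This section is deterministic. We assume from now on \eqref{03}, which
is implied by \eqref{02}. Fix $\gamma<\gamma_1<\gamma_2<\theta<1$, and
$0<\eta\le1/10$ such that $\gamma(1+\eta)<\gamma_1$ and
$\theta(1-\eta)\ge\gamma_2$. We shall further reduce $\eta$ below.

We define recursively numbers $\rho_m$, positive definite matrices
$\beta_m$ and ellipses $B_m$. To $\beta_m$ we associate
\begin{equation*}
R_m=(\det\beta_m)^{1/2}\;,\qquad |k|_m^2=k\cdot\beta_mk/R_m\;.
\end{equation*}
The number $R_m$ will play the role of the resistance at scale $2^m$.
Start with $\rho_0\ge K(1)$, $\beta_0=\mathrm{Id}$ and
$B_0=\{|k|\le1\}$. Except in the proof of Theorem \ref{t4},
$\rho_0=K(1)$. For $m\ge1$, let
\begin{gather*}
B_m=\{|k|_{m-1}\le2^{-m}\}\;,\qquad S_m=B_{m-1}\setminus B_m\;,\qquad
\kappa_m=\nu(S_m)\;,\\
V_m=\int_{B_{m-1}}\big(2^m|k|_{m-1}\big)^{2\theta}\nu(dk)\;,\qquad
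\rho_m=\max\{\rho_{m-1}+\kappa_m\,,\,V_m/\eta\}\;,\\
\beta_m=\beta_{m-1}-\frac1{\rho_m}\int_{S_m}
\frac{\beta_{m-1}k\otimes\beta_{m-1}k}{k\cdot\beta_{m-1}k}\,\nu(dk)\;.
\end{gather*}
By \eqref{03}, $V_m$ is finite. Set
\begin{equation*}
\delta_m=\kappa_m/\rho_m\;,\qquad v_m=V_m/\rho_m\;,\qquad
T_m=\delta_1+\dots+\delta_m\;,
\end{equation*}
so that $\delta_m\le v_m\le\eta$.

A linear change of variables with determinant one turns $|\cdot|_m$ into
the Euclidean norm on wave vectors and gradients. We call the new
variables the \emph{coordinates of order $m$}. In those of order $m-1$,
\begin{equation}
\label{06}
\beta_{m-1}=R_{m-1}\mathrm{Id}\;,\quad
\beta_m=R_{m-1}\Big(\mathrm{Id}-\frac{\Gamma_m}{\rho_m}\Big)\;,\quad
\Gamma_m=\int_{S_m}\frac{k\otimes k}{|k|^2}\,\nu(dk)\;.
\end{equation}
The matrix $\Gamma_m$ is nonnegative and has trace $\kappa_m$. Hence
$(1-\delta_m)\beta_{m-1}\le\beta_m\le\beta_{m-1}$ and
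\begin{equation}
\label{07}
\sqrt{1-\delta_m}\le\frac{R_m}{R_{m-1}}\le1-\frac{\delta_m}2\;,\qquad
2^{-\delta_m}\le\frac{|k|_m}{|k|_{m-1}}\le2^{\delta_m}\;.
\end{equation}
In particular, $R_m\le e^{-T_m/2}$, and $\rho_mR_m$ is nondecreasing,
thus at least $1$. The ellipse $B_m$ has area $\pi4^{-m}$, and these
ellipses decrease to $\{0\}$. More precisely,
\begin{equation}
\label{08}
2^m|k|_{m-1}\le4\cdot2^{-(1-\eta)(j-m)}\;,\quad k\in S_j\;,\ j\ge m\;.
\end{equation}

Let $K_m=\rho_0+\kappa_1+\dots+\kappa_m\le\rho_m$ and
$F(s)=\rho_0-K(1)+K(2^s)$. By \eqref{03},
$F(s+t)\le C4^{\gamma t}F(s)$ for $s,t\ge0$. By \eqref{07} and
\eqref{08},
\begin{equation}
\label{09}
F(m-T_m)\le K_m\le F(m+T_m)\;,\qquad
V_m\le16\sum_{j\ge m}4^{-\gamma_2(j-m)}\kappa_j\;.
\end{equation}

\begin{lemma}
\label{l2}
Assume \eqref{02}. Then $\sum_mv_m^2<\infty$, $\rho_n\asymp K(2^n)$ and
$R_n\asymp K(2^n)^{-1/2}$.
\end{lemma}

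\begin{proof}
Here $F(s)=K(2^s)$. By \eqref{02}, $\log F(s)\le C(1+s)^{1/5}$ and
\begin{equation*}
\log F(t)-\log F(s)\le C(t-s+1)(1+s)^{-4/5}\;,\quad 0\le s\le t\;.
\end{equation*}
Therefore $T_m\le\sum_{j\le m}\kappa_j/K_j\le\log K_m\le\log F(2m)\le
Cm^{1/5}$. The first part of \eqref{09} now shows that $K_m$ and
$K_{m-1}$ are both equal to $F(m)\{1+O(m^{-3/5})\}$. Thus
$\kappa_m\le Cm^{-3/5}F(m)$, and the second part gives the same bound
for $V_m$. This proves that $v_m\le Cm^{-3/5}$.

It follows that $\rho_m=\rho_{m-1}+\kappa_m$ for all large $m$. Hence
$\rho_m-K_m$ is eventually constant, and $\rho_m\asymp F(m)$. Moreover,
$1-\delta_m=\rho_{m-1}/\rho_m$ for large $m$, so that by \eqref{07}
$R_m/R_{m-1}=(\rho_{m-1}/\rho_m)^{1/2}\{1+O(\delta_m^2)\}$. The last
assertion follows.
\end{proof}

\begin{lemma}
\label{l3}
There is a constant $C$, which does not depend on $\rho_0$, such that
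$\log\{K(2^n)/\rho_0\}\le C(1+T_n)^2$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Since $T_j\le T_m+\eta(j-m)$ for $j\ge m$, by \eqref{09},
\begin{equation}
\label{10}
\kappa_j\le K_j\le C\,4^{T_m}\,4^{\gamma(1+\eta)(j-m)}F(m)\;,
\end{equation}
and $V_m\le C4^{T_m}F(m)$. As
$K_m\le\rho_m\le K_m+\max_{j\le m}V_j/\eta$,
\begin{equation}
\label{11}
C^{-1}4^{-T_m}F(m)\le\rho_m\le C\,4^{T_m}F(m)\;.
\end{equation}

Call $m$ \emph{forced} if $\rho_m=V_m/\eta$. We claim that each forced
$m$ is followed by an index $j\in[m,m+C(1+T_m)]$ such that
$\delta_j\ge c$, for some constant $c>0$. Let $j\ge m$ maximize
$4^{-\gamma_1j}\kappa_j$. This index exists by \eqref{10}. By
\eqref{09},
\begin{equation*}
V_i\le C\,4^{-\gamma_1(j-i)}\kappa_j\;,\quad m\le i\le j\;.
\end{equation*}
Since $\rho_i\le\rho_{i-1}+V_i/\eta$ and $m$ is forced,
$\rho_j\le\eta^{-1}\sum_{i=m}^jV_i\le C\kappa_j$. Thus
$\delta_j\ge c$. On the other hand, by \eqref{10} and \eqref{11},
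\begin{equation*}
\eta\rho_m=V_m\le C\,16^{T_m}\,
4^{-[\gamma_1-\gamma(1+\eta)](j-m)}\rho_m\;.
\end{equation*}
This bounds $j-m$ and proves the claim.

At most $T_n/c$ indices $j\le n$ satisfy $\delta_j\ge c$. The forced
indices in $[1,n]$ are therefore covered by $C(1+T_n)$ subintervals of
$[1,n]$, each of length at most $C(1+T_n)$. By \eqref{11}, $\log\rho_m$
increases by at most $C(1+T_n)$ across each of them. At any other index
it increases by $-\log(1-\delta_m)\le2\delta_m$. Hence
$\log(\rho_n/\rho_0)\le C(1+T_n)^2$, and we conclude with \eqref{11}.
\end{proof}

\section{Test functions and proof of Theorems \ref{t2} and \ref{t3}}
\label{sec3}

We consider in this section the diffusion. In the spectral
representation of $\psi$, the frequencies in $S_m$ define a stationary
Gaussian field $\psi_m$, $m\ge1$, and the frequencies outside $B_0$ a
stationary Gaussian field $\psi_0$. These \emph{layers} are independent.
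Let $U_m=\sum_{j>m}\nabla\psi_j$, so that
$\nabla\psi=\nabla\psi_0+U_0$.

Write $p\wedge q=p_1q_2-p_2q_1$ and
$\curl w=\partial_1w_2-\partial_2w_1$. Then
\begin{equation*}
Af=\nabla\psi\wedge\nabla f\;,\qquad
\|\curl w\|_{-1,\lambda}^2\le\int|w|^2dx\;.
\end{equation*}
Vector fields are transformed like gradients, so that $\wedge$ and
$\curl$ are the same in the coordinates of all orders. For a random
function $h$, let $\|h\|^2=\mb E\int|h|^2dx$. By the \emph{spectrum} of
$h$ we mean the support of its Fourier transform in $x$.

\begin{definition}
\label{d1}
A pair of level $m\ge0$ consists of a random function $f$ and a random
vector field $w$ such that $\|f\|$, $\|w\|<\infty$ and
\begin{itemize}
\item[(a)] their spectra are contained in $\{|k|_m\le10\cdot2^{-m}\}$;
\item[(b)] they depend only on the layers $\psi_j$, $j>m$, and have
  degree at most $j-m+1$ in $\psi_j$.
\end{itemize}
The source of the pair is the function $\curl w+U_m\wedge\nabla f$.
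\end{definition}

A random variable $Y$ has degree at most $d$ in $\psi_j$ if, given the
other layers, it belongs to the sum of the Wiener chaoses of $\psi_j$ of
orders $0,\dots,d$. If $X$ is a linear functional of $\psi_j$,
multiplication by $X$ is the sum of a creation and an annihilation
operator. Therefore \cite[Chapter 13]{ja},
\begin{equation}
\label{12}
\mb E[X^2Y^2]\le4(d+1)\,\mb E[X^2]\,\mb E[Y^2]\;.
\end{equation}
In this section $C_\theta$ denotes constants which depend only on
$\theta$. By \eqref{08}, for $j\ge m\ge1$,
\begin{equation}
\label{13}
4^m\,\mb E\big[|\nabla\psi_j(x)|_{m-1}^2\big]\le
16\cdot2^{-(1-\theta)(j-m)}V_m\;.
\end{equation}
We apply \eqref{12} to each layer and use the triangle inequality. For a
pair of level $m\ge1$ and every $x$, this gives
\begin{equation}
\label{14}
4^m\,\mb E\big[|w(x)|_{m-1}^2\,|U_m(x)|_{m-1}^2\big]\le
C_\theta\,V_m\,\mb E\big[|w(x)|_{m-1}^2\big]\;.
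\end{equation}

Define the quadratic forms
\begin{align*}
\mc E_m(f,w)&=\mb E\int\big\{\rho_m\,\nabla f\cdot\beta_m\nabla f
+w\cdot\beta_mw\big\}\,dx\;,\\
\mc H_m(f,w)&=4^m\sum_{i=1,2}\mc E_m(\partial_if,\partial_iw)\;,
\end{align*}
where $\partial_i$ refers to the coordinates of order $m$. The second
one measures the part of the energy carried by frequencies of order
$2^{-m}$. On pairs of level $m$, by (a), by \eqref{07} and since
$\eta\le1/10$,
\begin{equation}
\label{15}
\mc H_m\le100\,\mc E_m\;,\qquad \mc H_{m-1}\le\tfrac13\,\mc H_m\;.
\end{equation}

The next lemma is the main step. It adds one layer to the drift at a
cost which is of second order when $\mc H_m$ is small.

\begin{lemma}
\label{l4}
To each pair $(f,w)$ of level $m\ge1$ one can associate a pair
$(f',w')$ of level $m-1$, with the same source, such that
\begin{align}
\label{16}
\mc E_{m-1}(f',w')&\le(1+C_\theta\delta_mv_m)\,\mc E_m(f,w)
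+C_\theta\delta_m\,\mc H_m(f,w)\;,\\
\label{17}
\mc H_{m-1}(f',w')&\le\tfrac12\,\mc H_m(f,w)
+C_\theta\delta_m\,\mc E_m(f,w)\;.
\end{align}
The mean of $w'$ is a constant matrix times the mean of $w$. The
function $\phi=f'-f$ is centered given the layers $\psi_j$, $j>m$, and
\begin{equation}
\label{18}
4^{-m}\|\phi\|^2+\sup_x\mb E[\phi(x)^2]\le
C_\theta\,\frac{\delta_m}{\rho_mR_m}\,\mc E_m(f,w)\;.
\end{equation}
\end{lemma}

\begin{proof}
We work in the coordinates of order $m-1$ and omit the index $m$ from
$\rho$, $\kappa$, $\delta$ and $\Gamma$. Consider the stationary fields
$\Theta=\nabla\Delta^{-1}\psi_m$ and $Q=\nabla\Theta$. The symbol of $Q$
is the projection $k\otimes k/|k|^2$, and $|k|>2^{-m}$ on $S_m$. Hence,
at each point,
\begin{equation*}
\mb E[\psi_m^2]=\kappa\;,\quad \mb E[\psi_mQ]=\mb E[Q^2]=\Gamma\;,\quad
\mb E\big[|\Theta|^2\big]\le4^m\kappa\;.
\end{equation*}
Since $\nu$ is symmetric, $\Theta(x)$ is uncorrelated with $\psi_m(x)$
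and $Q(x)$. Set
\begin{equation*}
\phi=\frac{\Theta\cdot w}\rho\;,\quad f'=f+\phi\;,\quad
w'=w-\psi_m\nabla f'+\phi\,U_m+\nabla(\Theta\cdot\nabla f)\;.
\end{equation*}
The source is unchanged, because
$\curl(\psi_m\nabla f')=\nabla\psi_m\wedge\nabla f'$ and
$\curl(\phi U_m)=-U_m\wedge\nabla\phi$. The new pair has degree at most
$2$ in $\psi_m$, and its degree in each other layer has increased by at
most one. Its spectrum lies in the ball of radius
$2^\eta(10+4)2^{-m}\le10\cdot2^{1-m}$. Square integrability follows from
the estimates below, so that $(f',w')$ has level $m-1$.

Let $\mb E'$ be the expectation with respect to $\psi_m$ only. As
$\rho\nabla\phi=Qw+\sum_i\Theta_i\nabla w_i$,
\begin{equation}
\label{19}
\mb E'[\psi_m\nabla\phi]=\frac{\Gamma w}\rho\;,\qquad
\mb E'|\nabla\phi|^2\le
\frac{w\cdot\Gamma w+4^m\kappa|\nabla w|^2}{\rho^2}\;.
\end{equation}
By Wick's formula,
$\mb E'[\psi_m^2|\nabla\phi|^2]\le3\kappa\,\mb E'|\nabla\phi|^2$. Write
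\begin{equation*}
w'=\{w-\psi_m\nabla\phi\}+\{(Q-\psi_m)\nabla f\}
+\{(\nabla^2f)\Theta+\phi\,U_m\}\;.
\end{equation*}
The first term is even in the layer $\psi_m$, the second one is linear
in $(\psi_m,Q)$, and the third one is linear in $\Theta$. They are thus
orthogonal for $\mb E'$, and
\begin{align*}
\mb E'|w'|^2\le{}&|w|^2-\frac2\rho\,w\cdot\Gamma w
+3\kappa\,\mb E'|\nabla\phi|^2+\nabla f\cdot(\kappa-\Gamma)\nabla f\\
&+2\cdot4^m\kappa\,\big\{|\nabla^2f|^2+\rho^{-2}|w|^2|U_m|^2\big\}\;.
\end{align*}
Also, $\mb E'|\nabla f'|^2=|\nabla f|^2+\mb E'|\nabla\phi|^2$. Since
$\rho_{m-1}+\kappa\le\rho$ and $\Gamma\le\kappa$, we obtain from
\eqref{19} that
\begin{align*}
\mb E'\big[\rho_{m-1}|\nabla f'|^2+|w'|^2\big]\le{}&
\nabla f\cdot(\rho-\Gamma)\nabla f+w\cdot(1-\Gamma/\rho)w
+2\delta^2|w|^2\\
&+2\delta\,4^m\big\{\rho|\nabla^2f|^2+|\nabla w|^2
+\rho^{-1}|w|^2|U_m|^2\big\}\;.
\end{align*}
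Multiply by $R_{m-1}$, integrate and take expectations. By \eqref{06},
the first two terms on the right hand side give exactly $\mc E_m(f,w)$.
Estimating the last one with \eqref{14}, we get \eqref{16}.

The same bounds, with $\mc H_m\le100\,\mc E_m$, show that
$\mc E_{m-1}(f'-f,w'-w)\le C_\theta\delta\,\mc E_m(f,w)$. This
difference is a pair of level $m-1$. Hence \eqref{17} follows from
\eqref{15} and from the triangle inequality for $\mc H_{m-1}^{1/2}$.

By \eqref{19}, $\mb E[w']=(1-\Gamma/\rho)\mb E[w]$. Finally,
$\|\phi\|^2\le4^m\kappa\rho^{-2}\|w\|^2$. As the spectrum of $\phi$ has
area at most $C4^{-m}$, we also have
$\phi(x)^2\le C4^{-m}\int\phi^2$. This proves \eqref{18}.
\end{proof}

We now iterate this map, and add a new pair at each scale. Fix $N\ge1$.
For $1\le n\le N$, let $(f_n^\circ,w_n^\circ)$ be a pair of level $n$
such that $f_n^\circ$ is deterministic and
$\mc E_n(f_n^\circ,w_n^\circ)\le e_n$. Set $(f_N,w_N)=0$, and let
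$(f_{m-1},w_{m-1})$ be the image of $(f_m+f_m^\circ,w_m+w_m^\circ)$ by
Lemma \ref{l4}. The outcome of the construction is
\begin{equation*}
f=f_0\;,\qquad w=w_0-\psi_0\nabla f_0\;.
\end{equation*}
Clearly, $\mb E[f]=\sum_nf_n^\circ$, and $\curl w+Af$ is the sum of the
sources of the pairs $(f_n^\circ,w_n^\circ)$.

\begin{lemma}
\label{l5}
Suppose that, for $1\le m\le N$,
\begin{equation}
\label{20}
\mc E_m(f_m+f_m^\circ,w_m+w_m^\circ)\le
\mc E_m(f_m,w_m)+v_m\mc H_m(f_m,w_m)+2e_m\;.
\end{equation}
Let $\Pi_n=\exp(C_\theta\min\{\eta T_n,\sum_{j\le n}v_j^2\})$ and
$\Sigma=\sum_{n\le N}e_n\Pi_n$. Then
\begin{gather*}
\{\rho_0-K(1)+1\}\,\|\nabla f\|^2+\|w\|^2+4^{-N}\|f-\mb Ef\|^2
\le C_\theta\,\Sigma\;,\\
\sup_x\Var f(x)\le C_\theta\,\Sigma\,
\sum_{m\le N}\frac{\delta_m}{\rho_mR_m}\;.
\end{gather*}
\end{lemma}

\begin{proof}
Let $E_m=\mc E_m(f_m,w_m)$ and $H_m=\mc H_m(f_m,w_m)$. Once the new pair
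has been added, $\mc H_m$ is at most $(3/2)H_m+300e_m$, and $\mc E_m$ is
bounded both by $2E_m+2e_m$ and by \eqref{20}. Hence, by Lemma \ref{l4},
for some $C_1=C_1(\theta)$,
\begin{align*}
E_{m-1}&\le(1+C_1\delta_mv_m)E_m+C_1v_mH_m+C_1e_m\;,\\
H_{m-1}&\le\tfrac34H_m+C_1\delta_mE_m+C_1e_m\;.
\end{align*}
Let $\mu_0=0$, $\mu_m=\frac34\mu_{m-1}+C_1v_m$ and $Z_m=E_m+\mu_mH_m$.
Then $Z_N=0$ and
\begin{equation*}
Z_{m-1}\le(1+C_\theta\delta_m\mu_m)Z_m+C_\theta e_m\;.
\end{equation*}
Now $\mu_m\le4C_1\eta$ and, by Young's inequality for convolutions,
$\sum_{m\le n}\delta_m\mu_m\le4C_1\sum_{m\le n}v_m^2$. Therefore
$E_m\le C_\theta\Sigma$ for all $m$.

The field $\psi_0$ is independent of $(f_0,w_0)$ and has variance
$K(1)-1$. The first two terms in the statement thus add up to $E_0$.
The function $f-\mb Ef$ is the sum of the increments $\phi$ of Lemma
\ref{l4}, which are orthogonal at each point. The remaining bounds
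follow from \eqref{18} and from $\rho_mR_m\ge1$.
\end{proof}

From now on $\eta$ is so small that $\Pi_n\le e^{T_n/4}$. By Lemma
\ref{l3}, whenever $K(2^n)\ge\rho_0$,
\begin{equation}
\label{21}
R_n\Pi_n\le e^{-T_n/4}\le
C\exp\Big(-c\sqrt{\log\{K(2^n)/\rho_0\}}\,\Big)\;.
\end{equation}
We apply Lemma \ref{l5} twice, once for each variational principle.

\begin{lemma}
\label{l6}
For each $N\ge1$ there are $f$, $w$, $h$ such that $\zeta-Af=\curl w+h$
and
\begin{equation*}
4^{-N}\|f\|^2+\|\nabla f\|^2+\|w\|^2+4^N\|h\|^2\le
C\sum_{n=1}^NR_n\Pi_n\;.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\zeta_n$ have Fourier transform $\hat\zeta\,\mb 1_{S_{n+1}}$. Take
$f_n^\circ=0$ and, in the coordinates of order $n$,
$w_n^\circ=J\nabla\Delta^{-1}\zeta_n$. This pair has level $n$, its
source is $\zeta_n$, and its energy is at most
$CR_n\int_{S_{n+1}}|k|_n^{-2}dk\le CR_n=:e_n$.

By Lemma \ref{l4} and by induction, the spectrum of $\mb E[w_m]$ lies in
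$B_{m+1}$. Since $w_m^\circ$ is deterministic and its Fourier transform
vanishes on $B_{m+1}$, the two pairs in \eqref{20} are orthogonal. Thus
Lemma \ref{l5} applies.

Two parts of $\zeta$ are left. The part with frequencies in $B_{N+1}$ is
the function $h$, and $\|h\|^2\le C4^{-N}$. The part with frequencies
outside $B_1$ is the curl of a fixed vector field, all of whose
derivatives are square integrable. We add this field to $w$.
\end{proof}

\begin{lemma}
\label{l7}
Assume \eqref{02} and let $I_N=\sum_{n=1}^NK(2^n)^{-1/2}$. There are
$f$, $w$ such that $Af=-\curl w$, $\mb E[f(x)]\ge1/2$ for $|x|\le1/10$,
and
\begin{equation*}
4^{-N}\|f\|^2+\|\nabla f\|^2+\|w\|^2+\sup_x\Var f(x)\le C/I_N\;.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\Phi_n(x)$ be the average of $\cos(k\cdot x)$ over $k\in8S_{n+1}$.
Then $\Phi_n(x)\ge1/2$ for $|x|\le1/10$, $\int\Phi_n^2\le C4^n$ and
$\int|\nabla\Phi_n|_n^2\le C$. Set
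\begin{equation*}
a_n=K(2^n)^{-1/2}/I_N\;,\qquad f_n^\circ=a_n\Phi_n\;,\qquad
w_n^\circ=a_n\Phi_nU_n\;.
\end{equation*}
The spectra of $f_n^\circ$ and $w_n^\circ$ lie in
$\{2\le2^n|k|_n\le10\}$. This is thus a pair of level $n$, and its
source vanishes. Since $\mb E|U_n|_n^2\le C4^{-n}V_n$, we may take
$e_n=Ca_n^2\rho_nR_n$, with $C$ so large that in addition
$\mc E_n(0,w_n^\circ)\le v_ne_n$.

We check \eqref{20}. The spectrum of $\mb E[f_m]$ lies in $8B_{m+1}$, so
that $\nabla f_m$ and $\nabla f_m^\circ$ are orthogonal. On the spectrum
of $w_m^\circ$ we have $2^m|k|_m\ge2$. By Plancherel's identity and
Schwarz inequality, the cross term between $w_m$ and $w_m^\circ$ is
therefore at most
\begin{equation*}
\{\mc H_m(f_m,w_m)\,v_me_m\}^{1/2}\le v_m\mc H_m(f_m,w_m)+e_m\;.
\end{equation*}

By Lemma \ref{l2}, $\Pi_n$ is bounded and
$\rho_nR_n\asymp K(2^n)^{1/2}\asymp\rho_n^{1/2}$. Hence
$\Sigma\le C/I_N$ and
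$\sum_m\delta_m/(\rho_mR_m)\le C\sum_m\kappa_mK_m^{-3/2}\le C$. Finally,
$\sum_na_n=1$ and
$\|\mb Ef\|^2\le C\sum_n4^na_n^2\le C4^N\Sigma$. The result follows from
Lemma \ref{l5}.
\end{proof}

\noindent{\sl Proof of Theorems \ref{t2} and \ref{t3} for the
  diffusion.} Let $\lambda=4^{-N}$. The functions $f$ built above are
almost surely admissible, since $\|fb\|\le C\|f\|$ by \eqref{12} and
\eqref{13}. By \eqref{05} and Lemma \ref{l6},
\begin{equation*}
\mb E[G_\lambda]\le C\sum_{n=1}^NR_n\Pi_n\;.
\end{equation*}
Under the hypotheses of Theorem \ref{t3}, the series converges by
\eqref{21}. This proves that theorem.

Assume now \eqref{02}. By Lemma \ref{l2}, the last sum is at most
$CI_N$. Let $f$ be given by Lemma \ref{l7}, and let $Y$ be the
expression inside braces in \eqref{04}. Then $\mb E[Y]\le C/I_N$, while
$\<\zeta,f\>$ has mean at least $1/2$ and variance at most $C/I_N$. By
\eqref{04} and Schwarz inequality,
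$1/4\le2\,\mb E[G_\lambda]\,\mb E[Y]$, which is the lower bound.
Moreover,
\begin{equation*}
\mb P[G_\lambda\le tI_N]\le\mb P\big[\<\zeta,f\><\tfrac14\big]
+\mb P\Big[Y\ge\frac1{32\,tI_N}\Big]\le\frac C{I_N}+Ct\;.
\end{equation*}
Since $G_\lambda$ is monotone in $\lambda$, and since
$I(\lambda)\asymp I_N\asymp I_{N+1}$ for $4^{-N-1}\le\lambda\le4^{-N}$,
Theorem \ref{t2} follows. \qed

\section{Cycle random walks and proof of Theorem \ref{t4}}
\label{sec4}

We transfer the previous test functions to the lattice. Consider a cycle
random walk for which $c_s$ is bounded below by a positive constant. For
$x\in\bb Z^2$, let $\Lambda_x=x+[-1,1]^2$ and
\begin{equation*}
\epsilon(x)=1+\max_{y\sim x}c_s(x,y)+\sup|\psi(z)-W(a)|\;,
\end{equation*}
where the supremum is taken over the points $z$ and the faces $a$ in
$\Lambda_x$. Denote by $\bar h(x)$ the integral of a function $h$ over
$x+[-1/2,1/2]^2$. Note that $\bar\zeta$ is the indicator of the origin
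and that $\sum_x\bar h(x)^2\le\int h^2$.

\begin{lemma}
\label{l8}
Let $f\in C^2$, $w\in C^1$ and $h=\curl w+b\cdot\nabla f$. Denote by $g$
the restriction of $-f/2$ to $\bb Z^2$. Then, for the walk,
\begin{equation*}
D(g)+\|\bar h-Ag\|_{-1,\lambda}^2\le C\sum_{x\in\bb Z^2}
\Big\{\sup_{\Lambda_x}|w|^2
+\epsilon(x)^2\sup_{\Lambda_x}|\nabla f|^2\Big\}\;.
\end{equation*}
\end{lemma}

\begin{proof}
For an arc $(x,y)$, integrate along the segment from $a^-$ to $a^+$ and
set
\begin{align*}
\varphi(x,y)={}&\int_{a^-}^{a^+}(w+\psi\nabla f)\cdot dl
-\big\{W(a^+)f(a^+)-W(a^-)f(a^-)\big\}\\
&+\tfrac12\,c_a(x,y)\,[f(x)+f(y)]\;.
\end{align*}
This flow is anti-symmetric. By Stokes' formula, its first term has
divergence $\bar h$. The second one has no divergence, and the third one
has divergence $-Ag$. Thus $\dv\varphi=\bar h-Ag$ and
$\|\bar h-Ag\|_{-1,\lambda}^2\le\sum\varphi^2/c_s$. On the other hand,
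\begin{equation*}
\varphi(x,y)=\int_{a^-}^{a^+}\!\big\{w+[\psi-W(a^-)]\nabla f\big\}\cdot dl
+c_a(x,y)\Big\{\frac{f(x)+f(y)}2-f(a^+)\Big\}\;.
\end{equation*}
As $|c_a|\le c_s$, this is bounded by
$\sup_{\Lambda_x}|w|+2\epsilon(x)\sup_{\Lambda_x}|\nabla f|$. The bound
on $D(g)$ is immediate.
\end{proof}

\noindent{\sl Proof of Theorems \ref{t2} and \ref{t3} for the Gaussian
  cycle walk.} In this case
$\epsilon(x)\le C(1+\sup_{\Lambda_x}|\nabla\psi|)$. Let $f$, $w$ be
given by Lemma \ref{l6} or by Lemma \ref{l7}. By Sobolev's inequality,
the supremum of a function on $\Lambda_x$ is controlled by its norm in
$H^2(\Lambda_x)$. The spectra of $f_0$ and $w_0$ lie in a fixed ball, so
that their derivatives are bounded in norm by the functions themselves.
Since $\psi_0$ is independent of $f_0$, the expectation of
$\sum_x\sup_{\Lambda_x}|w|^2$ obeys the bound proved for $\|w\|^2$.

Let $X$ be a derivative of $\psi$ of order $1$, $2$ or $3$ at some
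point, and let $Y$ be the value of $f$, or of one of its derivatives, at
another point. Then $Y$ is independent of $\psi_0$ and has degree at
most $j+1$ in $\psi_j$. By \eqref{13} with $m=1$, the variance of the
part of $X$ due to $\psi_j$ decays geometrically in $j$. Thus
$\mb E[X^2Y^2]\le C\,\mb E[Y^2]$ by \eqref{12}. It follows that
\begin{equation*}
\mb E\sum_x\epsilon(x)^2\sup_{\Lambda_x}|\nabla f|^2\le C\|\nabla f\|^2\;,
\qquad \mb E\sum_x\epsilon(x)^2f(x)^2\le C\|f\|^2\;.
\end{equation*}
In particular, $g$ is admissible. In view of Lemma \ref{l8}, the
argument which ends Section \ref{sec3} applies with $g$ in place of $f$,
and with $f(0)=-2g(0)$ in place of $\<\zeta,f\>$. \qed
\medskip

\noindent{\sl Proof of Theorem \ref{t4}.} We may assume that
$0<\alpha'<\alpha<1$. Fix $\alpha''\in(\alpha',\alpha)$, and reduce
$\eta$ so that $\alpha'(1+2\eta)\le\alpha''<\alpha(1-\eta)$. The
variables $\sup_{\Lambda_x}|\nabla\psi|$ have a common law with Gaussian
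tails. Hence, almost surely,
\begin{equation}
\label{22}
\epsilon(x)\le\Xi\,(1+|x|)^{\alpha'}\;,\quad x\in\bb Z^2\;,
\end{equation}
for a finite random variable $\Xi$. To absorb this factor we treat each
dyadic component of $\zeta$ separately, with a large value of $\rho_0$.

Let $\chi$ be a smooth radial function equal to $1$ for $|k|\le1/2$ and
to $0$ for $|k|\ge1$. For $M\ge2$, let $\zeta^M$ have Fourier transform
$\hat\zeta(k)\{\chi(2^Mk)-\chi(2^{M+1}k)\}$. Perform the construction of
Section \ref{sec2} with $\rho_0=K(1)+4^{\alpha''M}$. Let
$n=\lfloor(1-\eta)M\rfloor$, and let
$w^\circ=J\nabla\Delta^{-1}\zeta^M$ in the coordinates of order $n$. By
\eqref{07}, $(0,w^\circ)$ is a pair of level $n$ with source $\zeta^M$.

Consider the weight $p(x)=1+|x|^2/r_M^2$, where $r_M=2^{(1+2\eta)M}$.
Since $|\cdot|_n^2$ has determinant one, the integral of $|k|_n^{-2}$
over the Euclidean unit circle is $2\pi$. Thus
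$\int|w^\circ|_n^2dx\le C$. By \eqref{07}, differentiating the Fourier
transform of $w^\circ$ costs at most a factor $C4^{\eta n}2^M\le Cr_M$.
Therefore
\begin{equation*}
\int|w^\circ|_n^2\,p\,dx\le C\;.
\end{equation*}

We claim that Lemmas \ref{l4} and \ref{l5}, with $N=n$, remain true when
$dx$ is replaced by $p\,dx$. Indeed, with two exceptions, their proofs
only use inequalities which hold at each point. The first exception is
the bound on $\phi(x)^2$, which persists as $p\ge1$. The second one is
$\mc H_m\le100\,\mc E_m$. If a function $u$ satisfies (a) in Definition
\ref{d1}, so does $x_iu$. Hence
\begin{equation*}
\big\|\,x_i|\nabla u|_m\big\|\le10\cdot2^{-m}\|x_iu\|+2^{\eta m}\|u\|\;.
\end{equation*}
Since $2^{\eta m}\le2^{-m}r_M$ for $m\le n$, the weighted forms satisfy
$\mc H_m\le C\,\mc E_m$ with an absolute constant. This proves the
claim. We reduce $\eta$, independently of $M$, to keep \eqref{21} with
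the new constants.

Apply the weighted Lemma \ref{l5} to the single pair $(0,w^\circ)$, for
which \eqref{20} is trivial. By the choice of $\eta$,
$\log\{K(2^n)/\rho_0\}\ge cM$ for large $M$. In view of \eqref{21}, we
obtain $f^M$, $w^M$ such that $\curl w^M+b\cdot\nabla f^M=\zeta^M$ and
\begin{equation*}
\mb E\int\big\{4^{\alpha''M}|\nabla f^M|^2+|w^M|^2+4^{-M}|f^M|^2\big\}
\,p\,dx\le Ce^{-c\sqrt M}\;.
\end{equation*}
Note that $(1+|x|)^{2\alpha'}\le Cr_M^{2\alpha'}p(x)\le
C4^{\alpha''M}p(x)$. We bound suprema by Sobolev norms, as in the
previous proof, and find that the expectation of
\begin{equation*}
Y_M=\sum_x\Big\{\sup_{\Lambda_x}|w^M|^2
+(1+|x|)^{2\alpha'}\sup_{\Lambda_x}|\nabla f^M|^2+4^{-M}f^M(x)^2\Big\}
\end{equation*}
is at most $Ce^{-c\sqrt M}$. Hence $Y=\sum_MY_M^{1/2}$ is almost surely
finite.

Let $\lambda=4^{-N}$ and $f=\sum_{M=2}^Nf^M$. As in Lemma \ref{l6},
$\zeta-\sum_{M=2}^N\zeta^M$ is the sum of the curl of a fixed vector
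field, with square integrable derivatives of all orders, and of a
function $h$ such that $\int h^2\le C\lambda$. By \eqref{05}, Lemma
\ref{l8} and \eqref{22}, $G_\lambda\le C(1+\Xi)^2(1+Y)^2$ for all $N$.
Thus $G_0<\infty$ almost surely. The hypotheses being invariant under
translations, every site is transient. \qed

\subsection{Oriented lattices}

We close with an example. Let $\xi_y$, $\xi'_x$, $x,y\in\bb Z$, be
random variables with values in $[-1,1]$. From $(x,y)$ the walk jumps to
$(x\pm1,y)$ at rate $(1\pm\xi_y)/2$, and to $(x,y\pm1)$ at rate
$(1\pm\xi'_x)/2$. This is a cycle random walk with $c_s=1/2$ and
\begin{equation*}
W(x+\tfrac12,y+\tfrac12)=\tfrac12\{S(y)-S'(x)\}\;,
\end{equation*}
where $S$, $S'$ are the two-sided partial sums of $\xi$, $\xi'$.

Suppose that $(S,S')$ can be coupled with independent fractional
Brownian motions $B$, $B'$ of index $H\in(0,1)$ in such a way that,
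almost surely,
\begin{equation*}
|S(n)-\sigma B(n)|+|S'(n)-\sigma'B'(n)|=O(|n|^{H-\varepsilon})
\end{equation*}
for some $\sigma,\varepsilon>0$ and $\sigma'\ge0$. We claim that the
walk is almost surely transient. Indeed, let $\psi$ be the field
$\{\sigma B(y)-\sigma'B'(x)\}/2$ with the frequencies $|k|>1$ removed.
Up to a constant, the removed part is a continuous stationary Gaussian
field, which grows more slowly than any power. Since
$K(r)\asymp r^{2H}$, Theorem \ref{t4} applies.

For independent fair signs, the Skorokhod embedding provides such a
coupling with $H=1/2$. We recover in this way the transience of the
Manhattan lattice \cite{bp} and, with $\xi'=0$ and a different constant
for the vertical conductances, that of the lattice of \cite{cp}. The
statement also covers correlated orientations, and it remains true if a
drift whose winding numbers are $O(|a|^{H-\varepsilon})$ is added, as
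long as the rates stay nonnegative and $c_s$ stays between two positive
constants.

\begin{thebibliography}{99}

\bibitem{abk1} S. Armstrong, A. Bou-Rabee, T. Kuusi: Superdiffusive
  central limit theorem for a Brownian particle in a
  critically-correlated incompressible random drift. Preprint (2024).

\bibitem{abk2} S. Armstrong, A. Bou-Rabee, T. Kuusi: Superdiffusion and
  anomalous regularization in self-similar random incompressible flows.
  arXiv:2601.22142 (2026).

\bibitem{av} S. Armstrong, V. Vicol: Anomalous diffusion by fractal
  homogenization. Ann. PDE {\bf 11} (2025).

\bibitem{bg} J.-P. Bouchaud, A. Georges: Anomalous diffusion in
  disordered media: statistical mechanisms, models and physical
  applications. Phys. Rep. {\bf 195}, 127--293 (1990).

\bibitem{bp} A. Bou-Rabee, Y. Peres: The randomly oriented Manhattan
  lattice in 2D is transient. arXiv:2609.07621 (2026).

\bibitem{br} J. Br\'emont: On planar random walks in environments
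  invariant by horizontal translations. Markov Process. Related Fields
  {\bf 22} (2016).

\bibitem{cp} M. Campanino, D. Petritis: Random walks on randomly
  oriented lattices. Markov Process. Related Fields {\bf 9}, 391--412
  (2003).

\bibitem{cht} G. Cannizzaro, L. Haunschmid-Sibitz, F. Toninelli:
  $\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl
  of the 2D GFF. Ann. Probab. {\bf 50} (2022).

\bibitem{cmow} G. Chatzigeorgiou, P. Morfe, F. Otto, L. Wang: The
  Gaussian free-field as a stream function: asymptotics of effective
  diffusivity in infra-red cut-off. Ann. Probab. {\bf 53} (2025).

\bibitem{fa} A. Fannjiang: Phase diagram for turbulent transport:
  sampling drift, eddy diffusivity and variational principles. Physica D
  {\bf 136}, 145--174 (2000).

\bibitem{fp} A. Fannjiang, G. Papanicolaou: Diffusion in turbulence.
  Probab. Theory Related Fields {\bf 105}, 279--334 (1996).

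\bibitem{gl} A. Gaudilli\`ere, C. Landim: A Dirichlet principle for non
  reversible Markov chains and some recurrence theorems. Probab. Theory
  Related Fields {\bf 158}, 55--89 (2014).

\bibitem{gn} N. Guillotin-Plantard, A. Le Ny: Transient random walks on
  2D-oriented lattices. Theory Probab. Appl. {\bf 52}, 699--711 (2008).

\bibitem{ja} S. Janson: {\sl Gaussian Hilbert Spaces}. Cambridge
  University Press, 1997.

\bibitem{klo} T. Komorowski, C. Landim, S. Olla: {\sl Fluctuations in
    Markov Processes}. Springer, 2012.

\bibitem{ko} T. Komorowski, S. Olla: On the superdiffusive behavior of
  passive tracer with a Gaussian drift. J. Stat. Phys. {\bf 108},
  647--668 (2002).

\bibitem{lms} C. Landim, M. Mariani, I. Seo: Dirichlet's and Thomson's
  principles for non-selfadjoint elliptic operators with application to
  non-reversible metastable diffusion processes. Arch. Ration. Mech.
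  Anal. {\bf 231}, 887--938 (2019).

\bibitem{pi} R. G. Pinsky: {\sl Positive Harmonic Functions and
    Diffusion}. Cambridge University Press, 1995.

\bibitem{tv} B. T\'oth, B. Valk\'o: Superdiffusive bounds on
  self-repellent Brownian polymers and diffusion in the curl of the
  Gaussian free field in $d=2$. J. Stat. Phys. {\bf 147}, 113--131
  (2012).

\end{thebibliography}

\end{document}
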